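# Wandering exponents of directed polymers in large finite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben Arous and Kivimae computed the wandering exponent of the elastic polymer after first sending the dimension $N$ to infinity. We work at fixed $N$ and at every temperature. For correlations decaying like $|z|^{-2\gamma}$ with $\gamma<1$, we prove that the wandering exponent is exactly $3/(4+2\gamma)$ in every dimension $N\ge N(\gamma)$. For short-range correlations we prove that it is at most $1/2+C/\log N$. The same results hold for the Brownian polymer, whose free energy fluctuation exponent is $(1-\gamma)/(2+\gamma)$ in the first case and at most $C/\log N$ in the second.

## 1. Introduction

### The models

Let $B$ be the Laplace transform of a finite positive measure on $(0,\infty)$. We consider three cases, with $0<\gamma<1$:

* **(P)** $B(y)=B_0(a+y)^{-\gamma}$ with $a,B_0>0$.
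* **(G)** $B(y)=y^{-\gamma+o(1)}$ as $y\to\infty$.
* **(S)** $B(y)=O(1/y)$. This includes exponentials and power laws with exponent at least $1$.

*The elastic polymer* of [BK] lives on the cycle $\delta\mathbb Z/\delta^{-1}\mathbb Z$, where $\delta=L^{-1/2}$ and $L\in\mathbb N$. For $u_x\in\mathbb R^N$ its Hamiltonian is
$$\mathcal H(u)=\frac\delta2\sum_x\Big(\mu|u_x|^2+\tau\frac{|u_{x+\delta}-u_x|^2}{\delta^2}\Big)+\sqrt\delta\sum_xV_x(u_x).$$
The $V_x$ are independent centered Gaussian fields with covariance $NB(|z-z'|^2/N)$. Write $\langle\cdot\rangle$ for the Gibbs average at inverse temperature $\beta$, and $[x]=\delta\lfloor x/\delta\rfloor$. Set
$$D_{L,\mu}(x)=\mathbb E\langle|u_{[x]}-u_0|^2\rangle,\qquad D^-=\liminf_{\mu\to0}\liminf_{L\to\infty}D_{L,\mu},\qquad D^+=\limsup_{\mu\to0}\limsup_{L\to\infty}D_{L,\mu}.$$
The wandering exponent is half the growth exponent of this mean-square displacement.

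*The Brownian polymer* of [RT] has partition function $Z_T=\int e^{V(u)}\rho(du)$. Here $\rho$ is Wiener measure on paths $[0,T]\to\mathbb R^N$, and $V$ is centered Gaussian with covariance $\int_0^TQ(u_t-u'_t)\,dt$. The inverse temperature is absorbed into $Q$.

### Previous results

Ben Arous and Kivimae [BK, Theorems 1.15 and 1.16] take $N\to\infty$ before $L\to\infty$ and $\mu\to0$. They obtain the wandering exponent $3/(4+2\gamma)$ in case (P), and $1/2$ for pure exponentials and pure power laws in (S). This confirms predictions of Mézard and Parisi [MP]. They expect that the order of limits does not matter, and they ask for an extension to general $B$.

At fixed $N\ge2$, Lacoin [L] proved the lower bound $3/(4+2\gamma)$ for the Brownian polymer with $Q(z)\asymp|z|^{-2\gamma}$, $\gamma<1$. The best upper bound I know of that holds at all temperatures is Méjane's $3/4$ [M, L], for long-range and short-range correlations alike. Diffusivity is known at weak disorder [CY].

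For the variance of the free energy, the general bound is $O(T)$. For short-range models it has been improved by a logarithmic factor [AZ, GK], following [BKS]. A power saving, with an unspecified exponent, was recently proved for planar Riemannian first-passage percolation [BSS]. Exact exponents are known for fractional Brownian environments [DEP], whose correlations do not decay.

### New results

There is an absolute constant $C_*$ for which the theorems below hold. Put
$$\varepsilon_N=\frac{C_*}{\log N},\qquad \chi_\gamma=\frac{1-\gamma}{2+\gamma},\qquad\text{so that}\quad 1+\chi_\gamma=\frac3{2+\gamma}.$$
Throughout, $N\ge2$ is **fixed** and $\varepsilon_N<1/2$. The constants in Theorems 1 and 2 may depend on $N$ and on the parameters of the model.

**Theorem 1 (elastic polymer).** For all $\beta,\tau>0$, as $x\to\infty$:

(a) In case (P), if $\varepsilon_N\le\chi_\gamma$, then $D^\pm(x)\asymp x^{3/(2+\gamma)}$.

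(b) In case (G), if $\varepsilon_N\le\chi_\gamma$, then $D^\pm(x)=x^{3/(2+\gamma)+o(1)}$.

(c) In case (S), $cx\le D^-(x)\le D^+(x)\le Cx^{1+\varepsilon_N}$.

**Theorem 2 (Brownian polymer).** Let $\mathcal R(T)$ denote either $\mathbb E\langle|u_T|^2\rangle$ or $\mathbb E\langle\sup_{t\le T}|u_t|^2\rangle$. As $T\to\infty$:

(a) If $Q(z)=B(|z|^2)$ with $B$ in case (P), and $\varepsilon_N\le\chi_\gamma$, then
$$\mathcal R(T)\asymp T^{3/(2+\gamma)},\qquad \operatorname{Var}\log Z_T\asymp T^{2\chi_\gamma}.$$

(b) In case (G) the same statement holds up to factors $T^{o(1)}$.

(c) If $Q\ge0$ is any continuous covariance with $Q(z)=O(|z|^{-2})$, then
$$NT\le\mathcal R(T)\le CT^{1+\varepsilon_N},\qquad\operatorname{Var}\log Z_T\le CT^{2\varepsilon_N}.$$

So for every covariance whose exponent is computed in [BK], that exponent is unchanged when $N\to\infty$ is taken last. For $\gamma<1$ it is attained exactly once $N\ge\exp(3C_*/(1-\gamma))$, and Lacoin's lower bound is then sharp. The constant $C_*$ is large and is not optimized. We do not claim exact diffusivity in the short-range case.

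### Method

We bound the logarithmic moment generating function $\Lambda_T$ of the centered free energy, uniformly over boundary conditions. This uniformity makes $\Lambda_T$ subadditive in $T$.

Suppose $\Lambda_T(1/\sigma)\le N$. Then, in a typical direction, the path fluctuates no more than a Brownian motion of diffusivity $O(\sigma)$. Shifting the path in a few directions therefore produces many nearly disjoint copies of the polymer, at an energy cost $O(\sigma)$ per unit of entropy. A second moment argument then gives $\Lambda_T(1/(K\sigma))=O(\sqrt N)$, with $K$ absolute. The room between $\sqrt N$ and $N$ lets us multiply $T$ by $N^{1/4}$ and repeat.

The use of cheap independent copies to prove concentration goes back to Dekking and Host [DH]. The use of shift invariance to turn concentration into displacement bounds is standard; see [M, DEHP].

## 2. A general concentration theorem

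Let $Q$ be a continuous covariance function on $\mathbb R^N$, let $m$ be a Borel measure on $\mathbb R$, and let $t\mapsto\alpha_t>0$ be measurable. For intervals $I=(s,t]$ and continuous paths $u$, let $V_I(u)$ be centered Gaussian with
$$\mathbb E\,V_I(u)V_{I'}(u')=\int_{I\cap I'}Q\big(\alpha_t(u_t-u'_t)\big)\,m(dt).$$
We always use jointly measurable versions. For $0<\gamma\le1$ and $A\ge1$, we make the following assumption.

**Hypothesis $(H_\gamma)$.** We have $Q(0)\le A$, $m(I)\le A(1+|I|)$ and $A^{-1}\le\alpha_t\le A$. For each $r\ge1$ there is a decomposition $Q=Q'+Q''$ into continuous covariance functions such that
$$Q'\ge0,\qquad Q'(z)\le Ar^{-2}\ \text{ for }|z|\ge r,\qquad Q''(0)\le Ar^{-2\gamma}.$$

A *bridge mixture* on $I$ is a probability measure $\rho$ on $C(\bar I;\mathbb R^N)$ under which the path, given its endpoints, is a standard Brownian bridge. The law of the endpoints is arbitrary. Define
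$$Z=\int e^{V_I(u)}\rho(du),\qquad F=\log Z,\qquad\Lambda_\rho(\lambda)=\log\mathbb Ee^{\lambda(F-\mathbb EF)}.$$
Let $\Lambda_T(\lambda)$ be the supremum of $\Lambda_\rho(\lambda)$ over all bridge mixtures on all intervals of length at most $T$.

**Theorem 3.** Assume $(H_\gamma)$ and put $\chi=\max(\varepsilon_N,\chi_\gamma)$. There is $c=c(A)>0$ such that
$$\Lambda_T(cT^{-\chi})\le N\qquad\text{for all }T\ge1.$$

We first collect the tools.

**Shifts.** For a deterministic continuous path $w$, the field $V(\cdot+w)$ has the same law as $V$. If $X$ is a functional of the field, $X^w$ denotes its value on the shifted field. We use the same notation for events.

**Concentration and convexity.** Gaussian concentration gives, for any probability measure $\rho$,
$$\Lambda_\rho(\lambda)\le\tfrac12\lambda^2Q(0)m(I).\tag{1}$$
Chen [C, Theorem 1] proved that if $f$ is a convex function of a standard Gaussian vector and has all exponential moments, then $\lambda^{-1}\log\mathbb Ee^{\lambda f}$ is convex on $\mathbb R$. Expand $V$ in independent Gaussian coordinates. The conditional expectations of $F$ given finitely many coordinates are convex and Lipschitz. Applying Chen's theorem to them and passing to the limit shows that $\Lambda_\rho(\lambda)/\lambda^2$ is nondecreasing on $\mathbb R\setminus\{0\}$. Hence
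$$\Lambda_\rho(s\lambda)\le s^2\Lambda_\rho(\lambda)\qquad(\lambda\ge0,\ |s|\le1).\tag{2}$$

**Subadditivity.** Let $\rho$ be a bridge mixture, let $I'\subset I$, and let $\mathbb E_{I'}$ integrate out the field on $I'$. Given the field outside $I'$, $F$ is a constant plus the free energy of a bridge mixture on $I'$. Therefore
$$\mathbb E_{I'}e^{\lambda(F-\mathbb E_{I'}F)}\le e^{\Lambda_{|I'|}(\lambda)}.\tag{3}$$
Split $I$ into $n$ equal blocks and reveal them in order. By Jensen's inequality, the martingale differences of $F$ obey the same conditional bound. Thus
$$\Lambda_{nT}(\lambda)\le n\Lambda_T(\lambda).\tag{4}$$

**Kahane's inequality** [K]. Let $X,\widehat X$ be centered Gaussian fields with bounded covariances, and suppose that the covariance of $X$ is pointwise at least that of $\widehat X$. Then, for every finite measure $\pi$ and $0<\lambda\le1$,
$$\mathbb E\Big(\int e^{X-\frac12\operatorname{Var}X}d\pi\Big)^\lambda\le\mathbb E\Big(\int e^{\widehat X-\frac12\operatorname{Var}\widehat X}d\pi\Big)^\lambda.\tag{5}$$

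**Tail bounds.** Let $\mathbf P_\lambda$ be the joint law in which the environment is weighted by $Z^\lambda/\mathbb EZ^\lambda$ and the path is then drawn from the Gibbs measure.

**Lemma 4.** Suppose that $\Lambda_\rho(1/\sigma)\le N$ with $\sigma\ge1$. Let $\xi$ be a function of the path. Suppose there are $v>0$ and a path $w$ such that, for all real $h$, the measure $e^{h\xi-h^2v/2}\rho$ is the translate of $\rho$ by $hw$. Then
$$\mathbf P_\lambda(\xi\ge y)\le\exp\Big(N-\frac{y^2}{4v\sigma}\Big)\qquad(y\ge0,\ 0\le\lambda\le1/\sigma).$$

*Proof.* The assumption gives
$$\langle e^{h\xi}\rangle=\exp\big(h^2v/2+F^{hw}-F\big).\tag{6}$$
Taking $h=y/v$ yields $\langle1_{\xi\ge y}\rangle\le\exp(-y^2/(2v)+F^{hw}-F)$. The left side is at most $1$, so we may raise the right side to the power $\theta=1/(2\sigma)$. Put $\bar F=F-\mathbb EF$. Since $Z^\lambda/\mathbb EZ^\lambda\le e^{\lambda\bar F}$,
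$$\mathbf P_\lambda(\xi\ge y)\le e^{-y^2/(4v\sigma)}\,\mathbb Ee^{\theta\bar F^{hw}+(\lambda-\theta)\bar F}.$$
As $|\lambda-\theta|\le\theta$, Cauchy–Schwarz and (2) bound the expectation by $e^N$. ∎

Write $\tilde u$ for $u$ minus the affine function with the same endpoints. By the Cameron–Martin formula, Lemma 4 applies under a bridge mixture to any linear combination $\xi$ of coordinates of $\tilde u$, with $v=\operatorname{Var}_\rho\xi$. Under a centered Gaussian $\rho$, it applies to linear combinations of coordinates of $u$.

## 3. Proof of Theorem 3

Put $n=\lfloor N^{1/4}\rfloor$. The main step is the following.

**Proposition 5.** There are absolute constants $C_1,K,N_0$, and a constant $c_0=c_0(A)>0$, with the following property. If $N\ge N_0$, $T\ge1$ and $0<\lambda\le c_0T^{-\chi_\gamma}$, then
$$\Lambda_{T/n}(K\lambda)\le C_1n^2\quad\Longrightarrow\quad\Lambda_T(\lambda)\le C_1n^2.$$

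*Proof of Theorem 3 from the proposition.* Enlarge $N_0$ so that $C_1n^3\le N$ and $n\ge N^{1/5}$ for $N\ge N_0$. Take $C_*=\max(5\log K,\log N_0)$. Then $\varepsilon_N<1/2$ implies $N\ge N_0$, and $n^\chi\ge K$.

Let $c=\min(c_0,1/A)$ and $\lambda_j=cn^{-j\chi}$. By (1), $\Lambda_1(\lambda_0)\le1$. Since $K\lambda_{j+1}\le\lambda_j$, induction gives $\Lambda_{n^j}(\lambda_j)\le C_1n^2$ for all $j$. For $n^j\le T<n^{j+1}$, (4) now gives
$$\Lambda_T(cT^{-\chi})\le\Lambda_{n^{j+1}}(\lambda_j)\le C_1n^3\le N.\qquad∎$$

*Proof of Proposition 5.* Set $k_0=2\cdot10^4+3$ and $C_1=9k_0$. Steps 1 and 5 will supply absolute constants $C_2$ and $q$, neither of which depends on $K$. Choose $K$ so that
$$K^2\ge4C_1,\qquad K\ge2\cdot10^4C_2q.$$
Then take $N_0$ large and $c_0\le\min(1/K,1/A)$ small.

Fix a bridge mixture $\rho$ on $I$ with $|I|\le T$. If $|I|\le1$, the conclusion follows from (1). Otherwise the hypotheses remain true with $|I|$ in place of $T$, so we may assume $|I|=T$.

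Split $I$ into blocks $1,\dots,n$ of length $\ell=T/n$, and put $\sigma=1/(K\lambda)\ge1$. By (4) and (2),
$$\Lambda_\rho(1/\sigma)\le C_1n^3\le N,\qquad\Lambda_\ell(2\lambda)\le n^2.\tag{7}$$

### Step 1. Regular paths

Let $d=qn$ and $H^2=C_2\sigma d$. We claim that there are mutually orthogonal $d$-dimensional subspaces $E_1,\dots,E_{n+1}$ of $\mathbb R^N$, with projections $\Pi_i$, such that the set
$$\Gamma=\Big\{u:\ |\Pi_i(\tilde u_t-\tilde u_s)|\le H\sqrt{|t-s|}\ \text{ for all }i\text{ and all }|t-s|\ge\ell\Big\}$$
satisfies $\mathbf P_\lambda(\Gamma)\ge9/10$.

For large $N$ we have $(n+1)d\le N$. Choose the subspaces by applying an independent uniform rotation to a fixed orthogonal family. Let $X=\tilde u_t-\tilde u_s$. Lemma 4 and a $1/2$-net of the unit sphere of size at most $5^N$ give
$$\mathbf P_\lambda\big(|X|^2>16\sigma|t-s|(3N+z)\big)\le e^{-z}\qquad(z\ge0).$$
Given $X$, concentration on the sphere shows that $|\Pi_iX|^2\le C(d+z)|X|^2/N$ except with probability $e^{-z}$. Use this for $z\le N$, and use $|\Pi_iX|\le|X|$ for $z>N$. With an absolute constant $C$, we obtain
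$$|\Pi_iX|^2\le C\sigma|t-s|(d+z)\quad\text{except with probability }2e^{-z}.\tag{8}$$

Apply (8) with $z=n$ to all pairs of block endpoints. Apply it with $z=n+k$ to all dyadic subintervals of generation $k\ge1$ of each block. The total failure probability, over all $i$, is at most $Cn^3e^{-n}\le1/10$.

When none of these bounds fails, the oscillation of $\Pi_i\tilde u$ on each block is at most
$$2\sum_{k\ge0}\sqrt{C\sigma\ell2^{-k}(d+n+k)}\le C'\sqrt{\sigma d\ell}.$$
Together with the bounds at the block endpoints, this gives $u\in\Gamma$ for an absolute $C_2$. By Fubini's theorem some deterministic choice of subspaces works. Fix one.

### Step 2. Removing the long-range part

Let $r=H\sqrt\ell$, so that $r^2=C_2qT/(K\lambda)$. For small $c_0$ we have $r/A\ge1$. Apply $(H_\gamma)$ at radius $r/A$, and write $V=V'+V''$ with independent summands. Then
$$\lambda\,m(I)\sup_{|z|\ge r/A}Q'(z)\le1,\qquad\lambda^2m(I)Q''(0)\le1.\tag{9}$$
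Indeed, the left sides are at most $C(A)\lambda^2$ and $C(A)\lambda^{2+\gamma}T^{1-\gamma}$. Both of these are at most $C(A)c_0^2$.

Let $\mathbb E''$ integrate out $V''$, and let $Z_\Gamma=\int_\Gamma e^{V_I}d\rho$. Define two functions of $V'$:
$$M=\frac{\mathbb E''Z^\lambda}{\mathbb EZ^\lambda},\qquad M_\Gamma=\frac{\mathbb E''Z_\Gamma^\lambda}{\mathbb EZ^\lambda}.$$
Thus $M$ is the density of the law of $V'$ under $\mathbf P_\lambda$.

Apply (1) to $V''$, conditionally on $V'$. With (9) and Jensen's inequality, this gives $(\mathbb E''Z^\lambda)^{1/2}\le e^{1/4}\mathbb E''Z^{\lambda/2}$. Hence, by (2),
$$\mathbb EM^{1/2}\le e^{1/4+\Lambda_\rho(\lambda/2)-\Lambda_\rho(\lambda)/2}\le e^{1/4-\Lambda_\rho(\lambda)/4}.\tag{10}$$
It remains to bound $\mathbb EM^{1/2}$ from below.

### Step 3. Distributing the entropy among the blocks

For $J\subset\{1,\dots,n\}$, let $\mathcal F_J$ be generated by $V'$ on the blocks in $J$, and put $M_J=\mathbb E[M\mid\mathcal F_J]$. Write $M_{\le j}=M_{\{1,\dots,j\}}$ and $Y_j=M_{\le j}/M_{\le j-1}$. Then $M=\prod_jY_j$. We need three estimates.

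First,
$$\mathbf E_\lambda Y_j^{-1}=1,\qquad\mathbf E_\lambda Y_j\le e^{n^2}.\tag{11}$$
The equality is immediate. For the inequality, let $\mathbb E_j$ integrate out both fields on block $j$. By (3), (7) and Jensen's inequality,
$$(\mathbb E_jZ^{2\lambda})^{1/2}\le e^{n^2/2}\,\mathbb E_jZ^\lambda.$$
Average over $V'$ on the later blocks and over $V''$ outside block $j$. The inequalities of Minkowski and Jensen give
$$\mathbb E\big[M_{\le j}^2\mid\mathcal F_{\{1,\dots,j-1\}}\big]\le e^{n^2}M_{\le j-1}^2.$$
Since $\mathbf E_\lambda Y_j=\mathbb E[M_{\le j}^2/M_{\le j-1}]$, this proves (11).

Second, for every $J$,
$$\mathbf E_\lambda\Big[M_J\Big/\prod_{j\in J}Y_j\Big]=\mathbb E\Big[M_J\prod_{j\notin J}Y_j\Big]=1.\tag{12}$$
To see the last equality, integrate out the blocks $j\notin J$ from last to first. At each stage, $Y_j$ is the only remaining factor that depends on block $j$, and it integrates to $1$. This identity plays the role of Shearer's entropy inequality.

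Third, $M_\Gamma\le M$ and
$$\mathbf E_\lambda[M_\Gamma/M]=\mathbf E_\lambda\big[\langle1_\Gamma\rangle^\lambda\big]\ge9/10.$$

By Markov's inequality, the following bounds hold simultaneously with $\mathbf P_\lambda$-probability at least $4/5-2ne^{-n}-2^ne^{-n}\ge1/2$:
$$M_\Gamma\ge M/2,\qquad -n<\log Y_j\le n^2+n\ \text{ for all }j,\qquad M_J\le e^n\prod_{j\in J}Y_j\ \text{ for all }J.$$
On this event the vector $(\lceil n^{-1}\log Y_j\rceil)_j$ lies in $\{0,\dots,n+1\}^n$. Let $\kappa$ be its most likely value on the event. Write $\kappa(J)=\sum_{j\in J}\kappa_j$ and $|\kappa|=\sum_j\kappa_j$. Then the event
$$\mathcal A=\Big\{M_\Gamma\ge\tfrac12e^{n|\kappa|-n^2}\Big\}\cap\bigcap_J\Big\{M_J\le e^{n\kappa(J)+n}\Big\}$$
satisfies
$$\mathbb E[M_\Gamma1_{\mathcal A}]\ge\tfrac14(n+2)^{-n}.\tag{13}$$

### Step 4. A random shift and its cost

For $1\le i\le n+1$, let $\mathcal G_i=\{j:\kappa_j\ge i\}$. Then $\sum_i|J\cap\mathcal G_i|=\kappa(J)$ for every $J$.

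Take independent Brownian motions in the spaces $E_i$, normalized so that an increment over time $t$ has mean square norm $t/2$. Let $b^i$ be the linear interpolation of the $i$th motion, with nodes at the endpoints of $I$ and at both endpoints of every block in $\mathcal G_i$. Set
$$w=100H\sum_i\widetilde{b^i}.$$
This path vanishes at the endpoints of $I$. We write $\mathsf P,\mathsf E$ for its law, which is independent of the environment.

The $i$th summand is zero if $\mathcal G_i$ is empty. Otherwise it has at most $3|\mathcal G_i|$ linear pieces, each of length at least $\ell$. Hence $\mathsf E\|\dot w\|_2^2\le\frac32\cdot10^4H^2|\kappa|$. Call $w$ *cheap* if $\|\dot w\|_2^2\le3\cdot10^4H^2|\kappa|$. This has probability at least $1/2$.

For cheap $w$ and $u\in\Gamma$, Cauchy–Schwarz over the linear pieces gives
$$\Big|\int\dot w\cdot d\tilde u\Big|+\tfrac12\|\dot w\|_2^2\le H\sqrt{3|\kappa|}\,\|\dot w\|_2+\tfrac12\|\dot w\|_2^2\le2\cdot10^4H^2|\kappa|\le\frac{n|\kappa|}\lambda.$$
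The last inequality uses $\lambda H^2=C_2qn/K$. By the Cameron–Martin formula, $Z\ge e^{-n|\kappa|/\lambda}Z_\Gamma^w$. Therefore
$$M\ge e^{-n|\kappa|}M_\Gamma^w\qquad\text{for cheap }w.\tag{14}$$

### Step 5. Independent shifts separate regular paths

Let $w'$ be an independent copy of $w$. For $u,u'\in\Gamma$, let $J(u,u')$ be the set of blocks containing a time $t$ with
$$|u_t+w_t-u'_t-w'_t|\le r.$$
Call $J$ *possible* if $J=J(u,u')$ for some $u,u'\in\Gamma$. This property depends only on $(w,w')$. We claim that
$$\mathsf P(J\text{ is possible})\le\exp\big(-n\kappa(J)+k_0n(n+1)\big).\tag{15}$$

For each $i$, list $J\cap\mathcal G_i$ in increasing order and cut it into groups of $k_0$ consecutive elements, discarding the remainder. In total there are at least $\kappa(J)/k_0-(n+1)$ groups.

In a group, mark the first, middle and last blocks. The two gaps between the marked blocks have lengths $\Delta_1,\Delta_2\ge10^4\ell$. Let $g=b^i-b'^i$, and let $X_1,X_2$ be its increments across these gaps. Call the group *separating* if:

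* the increment of $g$ across each marked block has norm at most $2\sqrt\ell$;
* $|X_1|\ge\frac12\sqrt{\Delta_1}$ and $|X_2|\ge\frac12\sqrt{\Delta_2}$;
* the angle between $X_1$ and $X_2$ is at least $\pi/3$.

These five increments are independent. One over a time $\Delta$ is $\sqrt{\Delta/d}$ times a standard Gaussian vector in $E_i$. So a group fails to be separating with probability at most $Ce^{-cd}$, with absolute constants. Fix the integer $q$ so that this is at most $e^{-k_0n}$. Different groups are independent. To prove (15), it thus suffices to show that one separating group makes $J$ impossible.

Suppose that $J=J(u,u')$ and that some group is separating. For some vectors $\mathbf v,\mathbf v_0\in E_i$,
$$\Pi_i(u_t+w_t-u'_t-w'_t)=100Hg_t+\Pi_i(\tilde u_t-\tilde u'_t)-t\mathbf v+\mathbf v_0.$$
Choose $s$ in the first marked block and $t$ in the middle one, at which the left side has norm at most $r$. The definition of $\Gamma$ gives
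$$|100H(g_t-g_s)-(t-s)\mathbf v|\le2r+2H\sqrt{t-s}\le5H\sqrt{\Delta_1}.$$
Since $g$ is linear on the marked blocks, $|g_t-g_s-X_1|\le4\sqrt\ell\le0.04\sqrt{\Delta_1}$. Hence
$$\Big|X_1-\frac{t-s}{100H}\mathbf v\Big|\le0.09\sqrt{\Delta_1}\le0.18|X_1|.$$
So $\mathbf v\ne0$, and its angle with $X_1$ is less than $\pi/6$. The same argument applies to $X_2$. This contradicts the third condition, and (15) follows.

### Step 6. The second moment

Consider the following function of $V'$:
$$\Sigma=\mathsf E\big[1_{\{w\text{ cheap}\}}\,M_\Gamma^w1_{\mathcal A^w}\big].$$
By shift invariance and (13), $\mathbb E\Sigma\ge\frac18(n+2)^{-n}$.

Fix $w,w'$, and let $V''_1,V''_2$ be independent copies of $V''_I$. Define
$$\mathcal Z_J=\iint_{\substack{u,u'\in\Gamma\\J(u,u')=J}}e^{V'_I(u+w)+V'_I(u'+w')+V''_1(u)+V''_2(u')}\rho(du)\rho(du').$$
This vanishes unless $J$ is possible. Since $\lambda\le1$,
$$M_\Gamma^wM_\Gamma^{w'}\le(\mathbb EZ^\lambda)^{-2}\sum_J\mathbb E[\mathcal Z_J^\lambda\mid V'].\tag{16}$$

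Condition on $\mathcal F_J$, $V''_1$ and $V''_2$. Let $V'_{J^c}$ be the part of $V'$ on the blocks outside $J$, and let $\widehat V'_{J^c}$ be an independent copy. Compare the two fields
$$X(u,u')=V'_{J^c}(u+w)+V'_{J^c}(u'+w'),\qquad\widehat X(u,u')=V'_{J^c}(u+w)+\widehat V'_{J^c}(u'+w').$$
Because $Q'\ge0$, the covariance of $X$ dominates that of $\widehat X$. If $J(u,u')=J$, the two shifted paths are more than $r$ apart outside the blocks in $J$. So (9) gives $\operatorname{Var}X-\operatorname{Var}\widehat X\le2/\lambda$ on the domain of integration.

By (5), we may replace $X$ by $\widehat X$ in the conditional $\lambda$th moment of $\mathcal Z_J$, at the cost of a factor $e$. Next drop all restrictions on $(u,u')$. The integral then factorizes into two factors that are independent given $\mathcal F_J$. This gives
$$\mathbb E[\mathcal Z_J^\lambda\mid\mathcal F_J]\le e\,(\mathbb EZ^\lambda)^2M_J^wM_J^{w'}.\tag{17}$$

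The event $\mathcal A^w$ is contained in the $\mathcal F_J$-measurable event $\{M_J^w\le e^{n\kappa(J)+n}\}$. Also $\mathbb EM_J^{w'}=1$. So (16) and (17) yield
$$\mathbb E\big[1_{\mathcal A^w}M_\Gamma^wM_\Gamma^{w'}\big]\le\sum_{J\text{ possible}}e^{1+n+n\kappa(J)}.$$
Average over $w,w'$ and apply (15). The factors $e^{n\kappa(J)}$ cancel, leaving
$$\mathbb E\Sigma^2\le2^ne^{1+n+k_0n(n+1)}.$$
For large $N$ it follows that
$$\mathbb P(\Sigma>0)\ge\frac{(\mathbb E\Sigma)^2}{\mathbb E\Sigma^2}\ge e^{-2k_0n^2}.$$

If $\Sigma>0$, then $\mathcal A^w$ occurs for a set of cheap $w$ of positive measure. By (14) and the definition of $\mathcal A$, almost surely on this event $M\ge\frac12e^{-n^2}$. Thus
$$\mathbb EM^{1/2}\ge2^{-1/2}e^{-n^2/2-2k_0n^2}.$$
Comparison with (10) gives
$$\Lambda_\rho(\lambda)\le3+2n^2+8k_0n^2\le C_1n^2.\qquad∎$$

## 4. Covariances and lower bounds

From now on, constants may depend on $N$ and on the model. Let $Q(z)=c_1B(c_2|z|^2)$ with $c_1,c_2>0$, and write
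$$Q(z)=\int e^{-s|z|^2}\nu(ds)=\int e^{ik\cdot z}\widehat Q(dk),\qquad\Theta(R)=\int_{|k|\le1/R}|k|^2\,\widehat Q(dk).$$
Any nonnegative covariance that is $O(|z|^{-2})$ has the decomposition required by $(H_1)$, with $Q''=0$. This covers case (S).

**Lemma 6.** In case (P), $Q$ has the decomposition required by $(H_\gamma)$, and $\Theta(R)\ge cR^{-2-2\gamma}$ for $R\ge1$. In case (G), it has the decomposition required by $(H_{\gamma'})$ for every $0<\gamma'<\gamma$, and $\Theta(R)\ge R^{-2-2\gamma-o(1)}$.

*Proof.* The spectral measure of $e^{-s|z|^2}$ is Gaussian with covariance $2s\,\mathrm{Id}$. Hence
$$\Theta(R)\ge c\int_{(0,R^{-2}]}s\,\nu(ds).\tag{18}$$

*Case (G).* Write $b(y)=\int e^{-sy}\nu(ds)=y^{-\gamma+o(1)}$. For every $\iota>0$,
$$b(s^{-1-\iota})-b(0)e^{-s^{-\iota}}\le\nu((0,s])\le e\,b(1/s).$$
So $\nu((0,s])=s^{\gamma+o(1)}$ as $s\to0$. Consequently $\nu((s^{1+\iota},s])=s^{\gamma+o(1)}$ for every $\iota>0$, and (18) gives the bound on $\Theta$.

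Let $Q'$ be the part of the mixture with $s>2r^{-2}\log r$. Then $Q'(z)\le Q(0)r^{-2}$ for $|z|\ge r$, and $Q''(0)\le Cr^{-2\gamma'}$.

*Case (P).* Here $\nu(ds)=cs^{\gamma-1}e^{-a's}ds$ for some $a'>0$, so (18) gives the bound on $\Theta$. For the decomposition, we may assume by scaling that $Q(z)=(1+|z|^2)^{-\gamma}$.

The function $p(y)=(1+|y|^2)^{\gamma-N}$ is integrable and positive definite. The integral $\int_{S^N}|\omega-\omega'|^{-2\gamma}d\omega'$ does not depend on $\omega\in S^N$. Under stereographic projection, this is the classical identity $Q=c\,|\cdot|^{-2\gamma}*p$.

Let $\psi$ be the self-convolution of the indicator of the ball of radius $1/2$. By homogeneity, $|z|^{-2\gamma}=c\int_0^\infty\psi(z/s)s^{-2\gamma-1}ds$. Therefore
$$Q=c\int_0^\infty\big(\psi(\cdot/s)*p\big)\,s^{-2\gamma-1}\,ds.$$
Each integrand is nonnegative and positive definite. Let $Q'$ be the part with $s\le r/2$. Then $Q''(0)\le Cr^{-2\gamma}$, and for $|z|\ge r$,
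$$Q'(z)\le C\int_{|y|\le r/2}|y|^{-2\gamma}p(z-y)\,dy\le Cr^{-N}\le Cr^{-2}.\qquad∎$$

In the next lemma the time set $I$ is an interval or a finite cycle, and $\alpha_t=1$. Its variance bound is a form of the inequality between exponents proved in [L].

**Lemma 7.** Let $\rho$ be centered Gaussian, with independent coordinates each of covariance $G(s,t)$.

(i) Let $\xi$ be a linear combination of coordinates of $u$, with $\operatorname{Var}_\rho\xi=v$. Then $\mathbb E\langle\xi^2\rangle\ge v$, and $\mathbf E_\lambda\xi^2\le v/\lambda$ for $0<\lambda\le1$.

(ii) If $\mathbb E\langle|u_t|^2\rangle\le R^2$ for all $t$, then
$$\operatorname{Var}F\ge\tfrac14m(I)R^2\Theta(R),\qquad\mathbb E\langle|u_s|^2\rangle\ge\tfrac14\Theta(R)\int_IG(s,t)^2\,m(dt).$$

*Proof.* (i) By (6) and shift invariance, $\mathbb E\log\langle e^{h\xi}\rangle=h^2v/2$ and $\mathbf E_\lambda[\langle e^{h\xi}\rangle^\lambda]=e^{\lambda h^2v/2}$. Differentiating twice at $h=0$ gives
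$$\mathbf E_\lambda\big[\langle\xi^2\rangle-(1-\lambda)\langle\xi\rangle^2\big]=v\qquad(0\le\lambda\le1).$$
Both claims follow.

(ii) Realize $V(u)=W(e_u)$, where $e_u(t,k)=e^{ik\cdot u_t}$ and $W$ is isonormal on the real Hilbert space $L^2(m\otimes\widehat Q;\mathbb C)$. By Gaussian integration by parts, the projection of $F$ on the first Wiener chaos has kernel
$$\phi_t(k)=\mathbb E\langle e^{ik\cdot u_t}\rangle.$$
For $|k|\le1/R$ we have $\operatorname{Re}\phi_t(k)\ge1/2$. This gives the variance bound.

The corresponding kernel for $F^{hw}$ is $e^{ihk\cdot w_t}\phi_t(k)$. Take $\xi=\mathbf e\cdot u_s$ for a unit vector $\mathbf e$, so that $w_t=G(s,t)\mathbf e$. By (6), $(F^{hw}-F)/h\to\langle\xi\rangle$ as $h\to0$. The convergence holds in $L^2$, because the difference quotients of $h\mapsto\log\langle e^{h\xi}\rangle$ are monotone. Fatou's lemma gives
$$\mathbb E\big[\langle\xi\rangle^2\big]\ge\iint G(s,t)^2(k\cdot\mathbf e)^2|\phi_t(k)|^2\,\widehat Q(dk)\,m(dt).$$
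Now sum over $\mathbf e$ in an orthonormal basis. ∎

## 5. Proof of Theorem 2

Wiener measure is a bridge mixture. So Theorem 3 gives $\Lambda_\rho(1/\sigma)\le N$ with $\sigma=CT^\chi$, where by Section 4 we may take
$$\chi=\chi_\gamma\ \text{ in (a)},\qquad\chi=\chi_\gamma+\iota\ \text{ in (b)},\qquad\chi=\varepsilon_N\ \text{ in (c)}.\tag{19}$$
Here $\iota>0$ is arbitrarily small.

By (2), $\operatorname{Var}F\le2N\sigma^2$. By Lemma 4, $\mathbb E\langle|u_t-u_s|^4\rangle\le C\sigma^2|t-s|^2$. Kolmogorov's chaining bound then gives $\mathcal R(T)\le CT^{1+\chi}$. This proves all the upper bounds.

Lemma 7(i) gives $\mathcal R(T)\ge NT$. Lemma 7(ii), with $R^2=CT^{1+\chi}$ and $G(T,t)=t$, gives
$$\operatorname{Var}F\ge\tfrac14TR^2\Theta(R),\qquad\mathcal R(T)\ge\tfrac1{12}T^3\Theta(R).$$
The lower bounds in (a) follow from Lemma 6 and the identities
$$1-\gamma(1+\chi_\gamma)=2\chi_\gamma,\qquad3-(1+\gamma)(1+\chi_\gamma)=1+\chi_\gamma.\tag{20}$$
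For (b), use the same bounds and let $\iota\to0$. ∎

## 6. Proof of Theorem 1

Rescale $u$ by $\sqrt{\beta\tau}$, and rename $\mu/\tau$ as $\mu$. The Gibbs weight becomes
$$\exp\big(V(u)-\tfrac12(u,\Omega_0u)\big),\qquad(u,u')=\delta\sum_xu_x\cdot u'_x.$$
The field $V$ has covariance $\delta\sum_xQ(u_x-u'_x)$, with $Q(z)=\beta^2NB(|z|^2/(N\beta\tau))$. The operator $\Omega_0$ is the Fourier multiplier
$$\Omega_0(p)=\mu+4\delta^{-2}\sin^2(p\delta/2),\qquad p\in2\pi\delta\mathbb Z\cap(-\pi/\delta,\pi/\delta].$$
Take $\chi$ as in (19), and put $\eta=(1+\chi)/2<1$. We assume that $\mu\le1/4$ and that $L$ is large in terms of $\mu$ and $x$. Constants do not depend on $L$, $\mu$ or $x$.

### Concentration on arcs

Define $\omega>0$ by $2\cosh(\omega\delta)=2+\mu\delta^2$. Then $\omega\le\sqrt\mu$, and $\omega\to\sqrt\mu$ as $L\to\infty$. Let $b$ be a standard Brownian motion, and put
$$U_x=e^{-\omega x}b_{\varphi(x)},\qquad\varphi(x)=\frac{\delta\,(e^{2\omega x}-1)}{2\sinh(\omega\delta)}.$$
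Given $U_x$, the vector $U_{x+\delta}$ is Gaussian with mean $e^{-\omega\delta}U_x$ and covariance $\delta e^{-\omega\delta}\mathrm{Id}$. Comparing quadratic forms shows that the Gaussian base measure on an arc, conditioned on the endpoints and the exterior, is a bridge of $U$ sampled on the grid.

On arcs of length at most $2\mu^{-1/2}$, we have $e^{-2}\le e^{-\omega x}\le1$ and $1/2\le\varphi'\le e^4$. Condition on the environment outside such an arc. We are then in the setting of Section 2, with $\alpha_{\varphi(x)}=e^{-\omega x}$ and with $m$ giving mass $\delta$ to $\varphi(x)$ for each grid point $x$ of the arc. The constant $A$ is independent of $L$ and $\mu$.

Let $1\le y\le2\mu^{-1/2}$. For every arc $I$ of length at most $y$, Theorem 3 and (2) give
$$\log\mathbb E_Ie^{\lambda(F-\mathbb E_IF)}\le C\lambda^2y^{2\chi}\qquad(|\lambda|\le cy^{-\chi}).\tag{21}$$

### The upper bounds

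Write $\|X\|^2=\mathbb E\langle|X|^2\rangle$. The averaged law of $u$ is invariant under rotations of the cycle.

Let $y\in[1,\mu^{-1/2}]$ be a multiple of $\delta$. The vector $u_{-y}-2\cosh(\omega y)u_0+u_y$ is a bounded multiple of the deviation of $u_0$ from its bridge mean on $[-y,y]$. Each coordinate has bridge variance at most $Cy$. Theorem 3 and Lemma 4, applied on this arc, give
$$\|u_{-y}-2\cosh(\omega y)u_0+u_y\|\le Cy^\eta.\tag{22}$$
The left side is at least $2(\cosh(\omega y)-1)\|u_0\|$. Taking $y=[\mu^{-1/2}]$, we obtain
$$\|u_0\|\le C\mu^{-\eta/2}.\tag{23}$$

It follows that $\|u_{-y}-2u_0+u_y\|\le Cy^\eta$ for every multiple $y\ge1$ of $\delta$. For $y\le\mu^{-1/2}$, use (22), (23) and $\cosh(\omega y)-1\le C\mu y^2$. For larger $y$, use (23) alone. Consequently
$$2\|u_y-u_0\|\le\|u_{2y}-u_0\|+Cy^\eta.$$
The increments are bounded by $2\|u_0\|$, so iteration gives
$$\|u_y-u_0\|\le C\sum_{j\ge0}2^{-j}(2^jy)^\eta\le C'y^\eta.$$
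Thus $D^+(x)\le Cx^{1+\chi}$, which proves all three upper bounds.

### The lower bounds

By Lemma 7(i), $D_{L,\mu}(x)$ is at least its value without disorder. As $L\to\infty$, that value tends to $N(1-e^{-\sqrt\mu x})/\sqrt\mu$. Letting $\mu\to0$ completes (c).

For (a) and (b), we compare with a model of larger mass. Fix $x\ge3$, $\mu\le x^{-2}$ and $0<\epsilon<1$. Put
$$\mathcal U=\{p:|e^{ip[x]}-1|\le\epsilon\},\qquad\Omega_1=\Omega_0+x^{-2}1_{\mathcal U^c},\qquad\Omega_2=\Omega_0+x^{-2}.$$
Let $Z_\Omega=\int e^{V(u)-(u,\Omega u)/2}du$, and define
$$f_0(\Omega)=\delta\,\mathbb E\log Z_\Omega,\qquad f_\lambda(\Omega)=\frac\delta\lambda\log\mathbb EZ_\Omega^\lambda.$$
We estimate three differences of $f_0$.

*From $\Omega_0$ to $\Omega_2$.* The model $\Omega_2$ has mass between $x^{-2}$ and $2x^{-2}$. By (23), Lemma 7(ii) applies to it with $R=Cx^\eta$. By Parseval's identity, its base covariance satisfies
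$$\delta\sum_yG(0,y)^2=\delta\sum_p\Omega_2(p)^{-2}\ge cx^3.$$
So Jensen's inequality gives
$$f_0(\Omega_0)-f_0(\Omega_2)\ge\frac{\mathbb E\langle|u_0|^2\rangle_{\Omega_2}}{2x^2}\ge cx\,\Theta(Cx^\eta).\tag{24}$$

*From $\Omega_0$ to $\Omega_1$.* Since $1_{\mathcal U^c}(p)\le\epsilon^{-2}|e^{ip[x]}-1|^2$, Jensen's inequality also gives
$$f_0(\Omega_0)-f_0(\Omega_1)\le\frac{D_{L,\mu}(x)}{2\epsilon^2x^2}.\tag{25}$$

*From $\Omega_1$ to $\Omega_2$.* Let $\Omega(s)=\Omega_1+s(\Omega_2-\Omega_1)$. By Lemma 7(i), for $0<\lambda\le1$,
$$-\frac d{ds}f_\lambda(\Omega(s))=\frac\delta2\mathbf E_\lambda\big(u,(\Omega_2-\Omega_1)u\big)\le\frac{N\delta}{2\lambda}\sum_p\frac{\Omega_2(p)-\Omega_1(p)}{\Omega(s)(p)}.$$
Integrating over $s\in[0,1]$ gives
$$f_\lambda(\Omega_1)-f_\lambda(\Omega_2)\le\frac{N\delta}{2\lambda}\sum_{p\in\mathcal U}\log\Big(1+\frac1{x^2\Omega_0(p)}\Big).$$
Since $\Omega_0(p)\ge\mu+4p^2/\pi^2$, dominated convergence applies to this Riemann sum. The upper limit of the right side as $L\to\infty$ is at most
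$$\frac N{4\pi\lambda}\int_{|e^{ipx}-1|\le\epsilon}\log\Big(1+\frac1{p^2x^2}\Big)dp\le\frac{C\sqrt\epsilon}{\lambda x}.$$

Next split the cycle into at most $C/(\delta x)$ arcs of length at most $x$. The bound (21) for the model $\Omega_2$, and the martingale argument used for (4), give
$$f_\lambda(\Omega_2)-f_0(\Omega_2)\le C\lambda x^{2\chi-1}\qquad(0<\lambda\le cx^{-\chi}).$$
Also $f_0(\Omega_1)\le f_\lambda(\Omega_1)$. Choosing $\lambda=c\epsilon^{1/4}x^{-\chi}$, we obtain
$$\limsup_{L\to\infty}\big(f_0(\Omega_1)-f_0(\Omega_2)\big)\le C\epsilon^{1/4}x^{\chi-1}.\tag{26}$$

Combining (24)–(26) and letting $\mu\to0$ gives
$$cx^3\,\Theta(Cx^\eta)\le\epsilon^{-2}D^-(x)+C\epsilon^{1/4}x^{1+\chi},$$
with constants independent of $\epsilon$.

In case (P), Lemma 6 and (20) bound the left side below by $cx^{1+\chi_\gamma}$. A small constant $\epsilon$ gives $D^-(x)\ge c'x^{1+\chi_\gamma}$, which completes (a).

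In case (G) we have $\chi=\chi_\gamma+\iota$, and the left side is at least $x^{1+\chi_\gamma-3\iota}$ for large $x$. Taking $\epsilon=x^{-20\iota}$ gives $D^-(x)\ge x^{1+\chi_\gamma-44\iota}$ for large $x$. Since $\iota$ is arbitrary, this completes (b). ∎
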